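\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sph}{\mathbb S}
\newcommand{\euc}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\htvol}{\operatorname{Vol^H}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\fl}{\mathrm f}
\newcommand{\all}{\mathrm{all}}
\newcommand{\sh}{\mathcal L}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{lema}{Lemma}
\newtheorem{theo}[lema]{Theorem}
\newtheorem{cor}[lema]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lema]{Definition}

\title[Best approximation with few flags or faces]
{Best approximation of convex bodies\\ by polytopes with few flags or faces,\\
and the volume of Hilbert balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the leading term in the least number of maximal flags of a polytope
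that approximates a given convex body. The formula holds for every convex body,
smooth or not, and its constant is explicit in every dimension.
We prove a formula of the same kind for the number of $k$-dimensional faces,
for every $k$.

As an application, we show that the volume of a large ball in a Hilbert geometry
of positive centro-projective area is asymptotic to an explicit universal
multiple of the least number of maximal flags of a polytope nested between the
ball and the body.
\end{abstract}

\maketitle

\section*{Introduction}

How complicated must a polytope be if it is to lie within Hausdorff distance
$\epsilon$ of a convex body $\Omega\subset\R^d$? The answer depends on what is
counted. Throughout, $d\ge2$ and
\[
n:=d-1 .
\]
For $0\le k\le n$, let $N_k(\epsilon,\Omega)$ be the least number of
$k$-dimensional faces of such a polytope. Define $N_\all(\epsilon,\Omega)$ in the
same way by counting all proper faces, and $N_\fl(\epsilon,\Omega)$ by counting
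\textsl{maximal flags}, that is, chains containing one face of each dimension.

Vernicos and Walsh~\cite{VW} proved that the exponent with which $N_\fl$ grows as
$\epsilon\to0$ is half the volume entropy of the Hilbert geometry on $\Omega$,
and that it is at most $n/2$. Arya, Arya, da~Fonseca and Mount~\cite{AAFM} then
constructed approximating polytopes with $O(\epsilon^{-n/2})$ faces.
We determine the coefficient of $\epsilon^{-n/2}$.
Let $\kappa$ denote the generalized Gauss curvature of $\partial\Omega$, which
exists almost everywhere by Alexandrov's theorem.

\begin{theo}\label{thm:flags}
For every convex body $\Omega\subset\R^d$,
\[
\lim_{\epsilon\to0}\epsilon^{n/2}N_\fl(\epsilon,\Omega)
 = n!\,\Bigl(\frac n4\Bigr)^{n/2}\int_{\partial\Omega}\sqrt\kappa .
\]
\end{theo}

Formulae of this shape are classical for vertices and for facets, when the
boundary is smooth. They are due to McClure--Vitale~\cite{MV} in the plane, and
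to Schneider~\cite{Sch}, Gruber~\cite{Gr} and B\"or\"oczky~\cite{Bo1} in general,
the last of these assuming only that $\partial\Omega$ is $C^2$.
The constant there involves the density of the thinnest covering of $\R^n$ by
equal balls, which is not known for $n\ge3$. For flags, the corresponding
extremal problem can be solved in all dimensions: the optimal pattern is the
tiling by cubes.

It is a long-standing problem to find such a formula for faces of intermediate
dimension. B\"or\"oczky~\cite{Bo2} obtained the order of magnitude for $C^2$
bodies, and B\"or\"oczky--Fodor--V\'igh~\cite{BFV} solved the problem for edges
when $d=3$ and the boundary is $C^2$. Since a three-dimensional polytope has four
maximal flags per edge, their result is also a special case of
Theorem~\ref{thm:flags}. To our knowledge, no case with $d\ge4$ and $0<k<n$ was
known, even for the ball. We solve the problem for all $d$ and $k$, with no
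assumption on the boundary.

\begin{theo}\label{thm:faces}
Let $\phi$ be one of $0,1,\dots,n,\all$. There is a constant
$\theta_\phi\in(0,\infty)$, depending only on $\phi$ and $d$, such that for every
convex body $\Omega\subset\R^d$,
\[
\lim_{\epsilon\to0}(2\epsilon)^{n/2}N_\phi(\epsilon,\Omega)
 =\theta_\phi\int_{\partial\Omega}\sqrt\kappa .
\]
Moreover, $\theta_k=\theta_{n-k}$.
\end{theo}

We describe $\theta_\phi$ as a least density, but we do not compute it.
The theorem can be restated in the more traditional form.

\begin{cor}\label{cor:inverse}
Let $\delta_k(N,\Omega)$ be the infimum of the Hausdorff distances from $\Omega$
to polytopes having at most $N$ faces of dimension $k$. Then,
\[
\lim_{N\to\infty}N^{2/n}\delta_k(N,\Omega)
 =\frac12\Bigl(\theta_k\int_{\partial\Omega}\sqrt\kappa\Bigr)^{2/n}.
\]
\end{cor}

Our proof allows the permitted error to vary along the boundary; see
Theorem~\ref{thm:general}. It therefore also covers inscribed and circumscribed
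polytopes, and it applies to the Hilbert geometry, as follows.
Suppose that the origin $o$ is interior to $\Omega$. Let $B(R)$ be the Hilbert
ball of radius $R$ about $o$, and let $\htvol$ be the Holmes--Thompson volume.
Denote by $M_\fl(R)$ the least number of maximal flags of a polytope $P$ with
$B(R)\subset P\subset\Omega$. For $x\in\partial\Omega$, let $\nu(x)$ be the outer
unit normal, and define $a(x)>0$ by $-a(x)x\in\partial\Omega$. The
\textsl{centro-projective area} of Berck--Bernig--Vernicos~\cite{BBV} is
\[
\mathcal C(\Omega):=\int_{\partial\Omega}
 \frac{\sqrt\kappa}{\langle x,\nu\rangle^{n/2}}
 \Bigl(\frac{2a}{1+a}\Bigr)^{n/2}dx .
\]

\begin{theo}\label{thm:hilbert}
For every convex body $\Omega\subset\R^d$ with $o$ in its interior,
\[
\lim_{R\to\infty}\frac{M_\fl(R)}{e^{nR}}=\frac{n!\,n^{n/2}}{2^n}\,\mathcal C(\Omega)
\qquad\text{and}\qquad
\lim_{R\to\infty}\frac{\htvol(B(R))}{e^{nR}}=\frac{\mathcal C(\Omega)}{n\,2^n}.
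\]
\end{theo}

The second limit was found in~\cite{BBV} for $C^{1,1}$ bodies and for planar
ones. Dividing one limit by the other turns the equality of exponents of
Vernicos and Walsh into an equality of leading terms, whenever the growth is of
the largest possible order.

\begin{cor}\label{cor:ratio}
Unless $\kappa$ vanishes almost everywhere,
\[
\lim_{R\to\infty}\frac{M_\fl(R)}{\htvol(B(R))}=n!\;n^{1+n/2}.
\]
\end{cor}

As in~\cite{Gr}, we reduce the problem to one about the paraboloid. Two things
stand in the way. First, an approximation with few $k$-faces might have very
many faces of other dimensions, and cutting and pasting would then create many
$k$-faces. We control this with the hard Lefschetz theorem of Karu~\cite{Karu},
which is needed only for the numbers $N_k$. Second, the part of the boundary that
does not resemble a paraboloid must be approximated at negligible cost. For this
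we prove a local version of the bound of~\cite{AAFM}.

\section{Preliminaries}

We write $\euc$ for the Euclidean unit ball of $\R^d$ and $\sph$ for its
boundary. Lebesgue measure is denoted by $\vol$, and the measure of
$E\subset\sph$ by $|E|$. The origin is always interior to $\Omega$.
The notation $A\lesssim B$ means that $A\le CB$ for a constant $C$, and
$A\asymp B$ means that $A\lesssim B\lesssim A$.

\subsection{Support functions and curvature}

Let $h=h_\Omega$ be the support function of $\Omega$. At almost every $u\in\sph$
it has a second order Taylor expansion. Let $f(u)$ be the determinant of its
Hessian on $u^\perp$. The function $f$ is integrable. The Gauss map takes the
points where $\kappa>0$ bijectively to the normals where $f>0$, with $\kappa f=1$,
and the area formula gives
\begin{equation}\label{eq:hug}
\int_{\partial\Omega}g(\nu(x))\sqrt{\kappa(x)}\,dx=\int_\sph g(u)\sqrt{f(u)}\,du
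\end{equation}
for Borel functions $g\ge0$; see Hug~\cite{Hug}.

We cover the sphere by $2d$ \textsl{charts}, namely the radial projections of
the facets of the cube $[-1,1]^d$. In a typical chart, $x\in[-1,1]^n$ represents
the vector $y=(x,1)$ and the direction $u=y/|y|$. Support functions become convex
functions of $x$, and a point $z\in\R^d$ becomes the affine function
$\ell_z(x):=\langle z,y\rangle$. If $A(x)$ is the Hessian of $h$ in the chart,
then
\begin{equation}\label{eq:chart}
\det A(x)=|y|^{-n-2}f(u)\qquad\text{and}\qquad du=|y|^{-n-1}dx .
\end{equation}

\subsection{Polyhedral functions}

A \textsl{polyhedral function} on a convex subset of $\R^n$ is the maximum of a
family of affine functions, called its \textsl{pieces}, of which only finitely
many are active on any bounded set. Here a piece is \textsl{active} at a point if
it attains the maximum there. The \textsl{cells} are the projections of the faces
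of the graph. A cell is determined by the set of pieces active at any one of its
relative interior points: it is the set where all these pieces are active.
A \textsl{flag} is a chain of cells of dimensions $0,1,\dots,n$.

The cells of the support function of a polytope $P$ in a chart are the sections
of the normal cones of $P$. Thus $k$-faces of $P$ correspond to $(n-k)$-cells, and
maximal flags correspond to flags. From now on, $\phi$ is one of the symbols
$0,\dots,n,\all,\fl$. We let $\phi(g,U)$ be the number of $(n-k)$-cells if
$\phi=k$, of all cells if $\phi=\all$, and of flags if $\phi=\fl$, of the function
$g$ that are contained in the set $U$. We refer to this count, and to the
corresponding count for a polytope, as the \textsl{complexity}.

Put $q(x):=|x|^2/2$. For a convex polytope $Q\subset\R^n$, let $Q^{-r}$ be the set
of points of $Q$ at distance greater than $r$ from $\partial Q$.

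\begin{lema}\label{lem:short}
Let $\ell$ be an affine function with $\ell\le q+1$ on a convex set $Q$. Then the
set $\{x\in Q:\ell(x)\ge q(x)-2\}$ has diameter less than $5$.
\end{lema}

\begin{proof}
At the midpoint of two points $x,x'$ of this set, $q-\ell$ is at most
$2-|x-x'|^2/8$ and at least $-1$. Hence $|x-x'|^2\le24$.
\end{proof}

\begin{lema}[Splicing]\label{lem:splice}
Let $g$ and $s$ be polyhedral functions on a convex polytope $Q$, with
$q-2\le g<s\le q+1$. Let $G$ be the maximum of $g$ and of those pieces of $s$ that
are active at some point of $Q\setminus Q^{-1}$. Then $g\le G\le s$ on $Q$, with
$G=s$ on $Q\setminus Q^{-1}$ and $G=g$ on $Q^{-6}$.
\end{lema}

\begin{proof}
Only the last statement is not immediate. By Lemma~\ref{lem:short}, each chosen
piece of $s$ is less than $q-2$ on $Q^{-6}$.
\end{proof}

\subsection{Caps and Macbeath regions}\label{sec:caps}

Let $M$ be a convex body with $r_0\euc\subset M\subset r_1\euc$. Here and in
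Section~\ref{sec:local}, constants depend only on $d$, $r_0$ and $r_1$.
For $u\ne0$ and $t>0$, define the \textsl{cap} and its volume by
\[
C(u,t):=\{z\in M:\langle z,u\rangle\ge(1-t)h_M(u)\},\qquad V(u,t):=\vol C(u,t).
\]
For $x\in M$ and $\lambda\ge1$, put
\[
D_\lambda(x):=M\cap\bigl(\lambda x-(\lambda-1)M\bigr).
\]
Write $\hat x:=(x,1)$, and order $\R^{d+1}$ by the cone over $M\times\{1\}$.
Then $D_\lambda(x)$ consists of the $z\in M$ with $\hat z\le\lambda\hat x$.
The set $D_2(x)$, which is symmetric about $x$, is the \textsl{Macbeath region}.
Let $v(x)$ be its volume, and put $M'(x):=x+\frac15(D_2(x)-x)$.
The following facts go back to Ewald--Larman--Rogers~\cite{ELR}.

\begin{lema}\label{lem:caps}
Let $\lambda,\mu\ge1$.
\begin{enumerate}[\rm(i)]
\item If $z\in D_\lambda(x)$, then $D_\mu(z)\subset D_{\lambda\mu}(x)$.
If $x\in C(u,t)$, then $D_\lambda(x)\subset C(u,\lambda t)$.
Also, $D_\lambda(x)-x\subset\lambda(D_2(x)-x)$.
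\item If $M'(x)$ meets $M'(x')$, then $x'\in D_2(x)$.
\item $V(u,\lambda t)\le\lambda^dV(u,t)$.
\item If $x$ is the centroid of $C(u,t)$, then
$C(u,\lambda t)\subset D_{(d+1)\lambda}(x)$ and $v(x)\asymp V(u,t)$.
\end{enumerate}
\end{lema}

\begin{proof}
Part (i) follows directly from the definitions. If $z\in M'(x)$, then
$\frac45\hat x\le\hat z\le\frac65\hat x$, and this gives (ii).
Let $z_0\in M$ maximize $\langle\cdot,u\rangle$. The homothety with center $z_0$
and ratio $1/\lambda$ takes each $z\in C(u,\lambda t)$ to a point $z'\in C(u,t)$.
This proves (iii), and shows that $\hat z\le\lambda\hat z'$.
A convex body $C$ with centroid $x$ satisfies $x-C\subset d(C-x)$, so
$\hat z'\le(d+1)\hat x$. This proves the inclusion in (iv), and the comparison of
volumes follows from (i) and (iii).
\end{proof}

The next lemma says that a cap of small volume is shared by a large set of
directions. It is a form of the reciprocity between the caps of a body and those
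of its polar that is used in~\cite{AAFM}.

\begin{lema}\label{lem:dual}
Let $x$ be the centroid of $C(u,t)$, where $u\in\sph$ and $t\le1$. There is a set
$T_x\subset\sph$ with $|T_x|\gtrsim t^d/v(x)$ such that, for all $u'\in T_x$,
\[
x\in C(u',\Lambda_0t)\qquad\text{and}\qquad V(u',t)\asymp v(x),
\]
where $\Lambda_0$ is a constant.
\end{lema}

\begin{proof}
Let $\ell(z):=(1+t)h_M(u)-\langle u,z\rangle$, so that $\ell(x)\le2t\,h_M(u)$.
Let $Y$ be $ct$ times the polar of $D_2(x)-x$, with $c$ a small constant.
By John's theorem, $\vol Y\gtrsim t^d/v(x)$.

Each $z\in M$ lies in $C(u,\lambda t)$ with $\lambda=\ell(z)/(t\,h_M(u))\ge1$.
By Lemma~\ref{lem:caps}(i) and (iv), it follows that
\[
|\langle\xi,z-x\rangle|\le c(d+1)\,\ell(z)/h_M(u),
\qquad\text{for all $\xi\in Y$ and $z\in M$.}
\]
So, for $c$ small enough, every $\xi\in Y$ has $|\xi|\le1/2$, and the function
$\ell'(z):=\ell(z)-\langle\xi,z-x\rangle$ is at least $\ell/2$ on $M$.
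Put $y:=u+\xi$. Then $h_M(y)\asymp1$ and
$h_M(y)-\langle y,z\rangle=\ell'(z)-\min_M\ell'$.

Taking $z=x$ gives $x\in C(y,\Lambda_0t)$, and hence $v(x)\lesssim V(y,t)$.
If $z\in C(y,t)$, then $\ell(z)/2\le\ell'(z)\le\ell(x)+t\,h_M(y)\lesssim t$.
Hence $V(y,t)\lesssim V(u,t)\asymp v(x)$.
Let $T_x$ be the radial projection of $u+Y$. Since $u+Y\subset2\euc$, we have
$|T_x|\gtrsim\vol Y$.
\end{proof}

\subsection{The general approximation problem}

Fix a number $\beta\ge0$, and continuous functions $\tau_\epsilon$ on $\sph$, for
small $\epsilon>0$, that are bounded above and below by positive constants
independent of $\epsilon$. Assume that, for almost every $u$, the limit
\begin{equation}\label{eq:tau}
\tau(u):=\lim_{\epsilon\to0,\ u'\to u}\tau_\epsilon(u')
\end{equation}
exists. Let $H_\epsilon$ be the support function of $\Omega+\beta\epsilon\euc$.
Call a polytope $P$ \textsl{admissible} if
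\[
H_\epsilon-\epsilon\tau_\epsilon\le h_P\le H_\epsilon\qquad\text{on $\sph$,}
\]
and let $\mathcal N_\phi(\epsilon)$ be the least complexity of an admissible
polytope.

\begin{theo}\label{thm:general}
With the constants $\theta_\phi$ of Definition~\ref{def:theta} below,
\[
\lim_{\epsilon\to0}\epsilon^{n/2}\mathcal N_\phi(\epsilon)=\theta_\phi\,I,
\qquad\text{where } I:=\int_\sph \sqrt f\;\tau^{-n/2}\,du .
\]
\end{theo}

Approximation within Hausdorff distance $\epsilon$ is the case $\beta=1$,
$\tau_\epsilon=2$. For inscribed polytopes one takes $\beta=0$, $\tau_\epsilon=1$,
and for circumscribed ones $\beta=1$, $\tau_\epsilon=1$.

\section{Approximating the paraboloid}

\begin{quote}
We define $\theta_\phi$ as the least density of complexity of a polyhedral
function close to $q$. We compute it for flags, and we show in every case that
periodic functions come arbitrarily close to attaining it.
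\end{quote}

\subsection{Approximants}

\begin{defi}\label{def:theta}
An \textsl{approximant} is a polyhedral function $g$ on $\R^n$ with
$q-1\le g\le q$. Put
\[
\theta_\phi:=\liminf_{L\to\infty}\ L^{-n}\min_g\ \phi\bigl(g,(0,L)^n\bigr),
\]
the minimum being over all approximants.
\end{defi}

If $q-t\le g\le q$, then $g(\sqrt t\,\cdot)/t$ is an approximant. So, allowing an
error $t$ instead of $1$ multiplies densities by $t^{-n/2}$.

\begin{lema}\label{lem:duality}
Every cell of an approximant has diameter less than $3$. We have
$0<\theta_\phi<\infty$ and $\theta_k=\theta_{n-k}$.
\end{lema}

\begin{proof}
The Legendre transform of an approximant $g$ satisfies $q\le g^*\le q+1$, so
$g^*-1$ is an approximant. Taking subdifferentials gives a bijection from the
$j$-cells of $g$ to the $(n-j)$-cells of $g^*$. If $x$ and $\xi$ lie in
corresponding cells, then $g(x)+g^*(\xi)=\langle x,\xi\rangle$, and therefore
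\[
\tfrac12|x-\xi|^2=(q-g)(x)+(q-g^*)(\xi)\le1 .
\]
Thus cells have diameter at most $2\sqrt2$, and each lies within distance
$\sqrt2$ of its dual. This gives $\theta_k=\theta_{n-k}$. Every ball of radius $3$
contains an $n$-cell and all its faces, so $\theta_\phi>0$. Taking the maximum of
the tangent planes of $q$ at the points of a fine lattice shows that
$\theta_\phi<\infty$.
\end{proof}

\begin{lema}\label{lem:locallower}
For each $\delta>0$ there is an $r$ with the following property. If $1\le t\le2$,
and $g$ is polyhedral on a convex polytope $Q$ and satisfies $q-t\le g\le q$ there,
then
\[
\phi(g,\operatorname{int}Q)\ge(\theta_\phi-\delta)\,t^{-n/2}\vol(Q^{-r}).
\]
\end{lema}

\begin{proof}
By scaling, we may take $t=1$. Choose $L$ so that every approximant has complexity
at least $(\theta_\phi-\delta)(L+20)^n$ in $(0,L)^n$. The same then holds in every
translate $\Gamma$ of this cube, because translating $q$ changes it by an affine
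function. Let $\Gamma_j$ be the concentric cube of side $L+2j$, and suppose that
$\Gamma_{10}\subset Q$. We claim that $g$ agrees on $\Gamma_1$ with an approximant.

Let $\ell$ be a piece that is active at a point $x\in\Gamma_5$, and write
$q-\ell=\frac12|\cdot-b|^2+c$. If $|x-b|>2$, then $q-\ell$ would decrease by more
than $2$ on moving a distance $2$ from $x$ towards $b$, and would become negative
in $Q$. So $b\in Q$, whence $c\ge0$, and $\ell\le q$ on all of $\R^n$.
Take the maximum of all these pieces and of the tangent planes of $q$ at the
points outside $\Gamma_3$ of a lattice of covering radius $1$. The result is an
approximant. On $\Gamma_1$ the tangent planes are at most $q-2$, which proves the
claim.

Now tile $\R^n$ by cubes of side $L+20$. If $r$ exceeds their diameter, those that
meet $Q^{-r}$ lie in $Q$. Summing over them gives the result.
\end{proof}

\subsection{The constant for flags}

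We dissect the cells into orthoschemes, a device used by Rogers~\cite{Ro} for
packings of balls.

\begin{lema}\label{lem:thetaflag}
We have $\theta_\fl=n!\,(n/2)^{n/2}$, and this density is attained by an
approximant whose cells form a tiling by equal cubes.
\end{lema}

\begin{proof}
Let $W$ be an $n$-cell of an approximant, and let $\ell$ be its piece. Since
$\ell\le q$, we have $q-\ell=\frac12|\cdot-b|^2+c$ with $c\ge0$. So $W$ lies
within distance $\sqrt2$ of $b$. For each face $F$ of $W$, let $b_F$ be the
orthogonal projection of $b$ onto the affine hull of $F$. If $F'$ is a facet of a
$j$-face $F$, then the distance from $b_F$ to the affine hull of $F'$ is
$|b_F-b_{F'}|$. The pyramids with apex $b_F$ over the facets of $F$ cover $F$, so
\[
\vol_jF\le\frac1j\sum_{F'}|b_F-b_{F'}|\,\vol_{j-1}F' .
\]
By induction,
\[
\vol W\le\frac1{n!}\sum_{F_0\subset\dots\subset F_n=W}\
 \prod_{j=1}^n|b_{F_j}-b_{F_{j-1}}| .
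\]
For each flag, the $n$ vectors $b_{F_j}-b_{F_{j-1}}$ are mutually orthogonal and
their sum is $b-b_{F_0}$. The sum of their squared lengths is therefore at most
$2$, and the product of their lengths is at most $(2/n)^{n/2}$. Hence $W$ belongs
to at least $n!\,(n/2)^{n/2}\vol W$ flags. The $n$-cells contained in $(0,L)^n$
cover $[3,L-3]^n$, and the lower bound follows.

For the upper bound, let $g$ be the maximum of the tangent planes of $q$ at the
points of $\lambda\Z^n$, with $\lambda^2=8/n$. Then $q-g$ is half the squared
distance to this lattice, which is at most $1$. The cells are cubes of side
$\lambda$, so the density of flags is $2^nn!/\lambda^n=n!\,(n/2)^{n/2}$.
\end{proof}

\subsection{An inequality between face numbers}

For subcomplexes of simplicial polytopes, inequalities of the following kind come
from the work of Kalai~\cite{Ka}. We need one for arbitrary polytopes.

We use the combinatorial intersection cohomology of
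Barthel--Brasselet--Fieseler--Kaup~\cite{BBFK} and Bressler--Lunts~\cite{BL}.
Let $\sigma\subset\R^{d+1}$ be the cone over a $d$-dimensional polytope, and let
$S$ be the ring of polynomials on $\R^{d+1}$, with linear forms in degree one.
The minimal extension sheaf $\sh$ on the fan of faces of $\sigma$ is a sheaf of
finitely generated graded $S$-modules with the following properties.
\begin{enumerate}[(a)]
\item It is flabby: the restriction from any subfan to a smaller one is onto.
\item For each face $\rho$ of $\sigma$, the module $\sh(\rho,\partial\rho)$ of
sections on $\rho$ that vanish on its proper faces is free over
$S_\rho:=S/(\rho^\perp)$. Its generators have degree at most $\dim\rho$, and
exactly one has degree $\dim\rho$.
\item The module $\sh(\sigma)$ is generated in degrees at most $d/2$.
\end{enumerate}
Properties (a) and (b) are proved in~\cite{BBFK,BL}. The second is Poincar\'e
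duality between $\sh(\rho,\partial\rho)$ and the free module $\sh(\rho)$, whose
generators have non-negative degree, with exactly one of degree zero.
Property (c) is the standard consequence of Karu's hard Lefschetz
theorem~\cite{Karu}.

\begin{lema}\label{lem:lefschetz}
Let $i\ge(d-1)/2$. Let $X$ be a set of $i$-faces of a $d$-dimensional polytope,
and let $X'$ be the set of all their $(i-1)$-faces. Then
$\#X\le(d+1-i)\,\#X'$.
\end{lema}

\begin{proof}
Let $\Delta$ be the fan generated by the cones over the members of $X$, which have
dimension $i+1$. Let $\Delta'$ consist of its cones of smaller dimension. By (a),
there is an exact sequence
\[
0\to\bigoplus_{\rho\in\Delta\setminus\Delta'}\sh(\rho,\partial\rho)
 \to\sh(\Delta)\to\sh(\Delta')\to0 .
\]
Tensor it over $S$ with $\R$, and take the part of degree $i+1$. By (b), the first
term gives a space of dimension $\#X$. The second gives zero, since $\sh(\Delta)$
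is a quotient of $\sh(\sigma)$ and $i+1>d/2$. Therefore,
\[
\#X\le\dim\Tor_1^S\bigl(\sh(\Delta'),\R\bigr)_{i+1}.
\]
By (a), the module $\sh(\Delta')$ has a filtration whose successive quotients are
the $\sh(\rho,\partial\rho)$ with $\rho\in\Delta'$. The right-hand side is at most
the sum of the corresponding dimensions for these quotients. Now
$\Tor_1^S(S_\rho,\R)$ is the space $\rho^\perp$, in degree one. So only generators
of degree $i$ contribute. By (b), there is one of these if $\dim\rho=i$, and none
if $\dim\rho<i$. Each contributes $\dim\rho^\perp=d+1-i$.
\end{proof}

\subsection{Periodic approximants}

An approximant $g$ is \textsl{periodic} if $g-q$ is invariant under a lattice.
Its cells are then permuted by the lattice, and its \textsl{density} is its
complexity per unit volume.

\begin{lema}\label{lem:periodic}
For each $\delta>0$, there is a periodic approximant of density at most
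$\theta_\phi+\delta$.
\end{lema}

\begin{proof}
For flags this is Lemma~\ref{lem:thetaflag}. Suppose that $\phi$ counts $j$-cells.
The duality of Lemma~\ref{lem:duality} preserves periodicity and density, so we
may assume that $j\ge n/2$.

Fix $0<\alpha<1/2$. Let $s$ be the maximum of the tangent planes of $q$ at the
points of a lattice $\lambda\Z^n$, fine enough that $s\ge q-\alpha$. Constants
below may depend on $\alpha$ but not on $L$. For arbitrarily large $L$, there is
an approximant $g$ with at most $(\theta_\phi+\alpha)L^n$ cells of dimension $j$ in
$(0,L)^n$.

Consider the cubes $[r,L-r]^n$, where $r\le\sqrt L$ is a positive multiple of
$20$. The $9$-neighborhoods of their boundaries are disjoint and lie in $(0,L)^n$.
So, for one of these cubes, which we call $Q$, this neighborhood contains only
$O(L^{n-1/2})$ of the $j$-cells of $g$.

Let $\mathcal B$ be the set of cells of $g$ of dimension at least $j$ that meet
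$Q\setminus Q^{-6}$. They lie in the neighborhood just mentioned, and so do their
$j$-faces. Their lifts to the graph are faces of a $d$-dimensional polytope,
obtained by truncating the epigraph of $g$. Since $j\ge n/2$, we can apply
Lemma~\ref{lem:lefschetz} successively in all dimensions above $j$. We get
\[
\#\mathcal B=O(L^{n-1/2}).
\]

Apply Lemma~\ref{lem:splice} on $Q$ to the functions $g-2\alpha$ and $s$, and extend
the result by $s$ outside $Q$. Let $L'$ be the least multiple of $\lambda$ that is
at least $L$. Define $G$ to agree with this function on $[0,L']^n$, with $G-q$
invariant under $L'\Z^n$. Since $G=s$ near the boundary of each period cube, $G$ is
convex and polyhedral. Also, $q-1-2\alpha\le G\le q$.

We count the $j$-cells of $G$ in a period. On the open set $Q^{-6}$ we have
$G=g-2\alpha$, so at most $(\theta_\phi+\alpha)L^n$ of them meet this set.
Let $Z$ be any other $j$-cell, and let $x\in[0,L']^n\setminus Q^{-6}$ be a relative
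interior point of it. Each piece of $s$ that is active for $G$ at $x$ touches $q$
at a lattice point within distance $2$ of $x$.

If only pieces of $s$ are active at $x$, there are thus $O(L^{n-1/2})$
possibilities for $Z$. Otherwise $x\in Q$, and the remaining active pieces are
those that define the cell $F$ of $g$ having $x$ in its relative interior. Then
$Z\subset F$, so $F\in\mathcal B$. As $F$ has diameter less than $3$, it arises in
this way from $O(1)$ cells $Z$.

The density of $G$ is therefore at most $\theta_\phi+\alpha+O(L^{-1/2})$.
Rescaling $G$ to an approximant multiplies this by $(1+2\alpha)^{n/2}$. It remains
to take $\alpha$ small and then $L$ large.

If $\phi=\all$, we use the same argument with all cells in place of $j$-cells.
The bound on $\#\mathcal B$ then comes directly from the choice of $Q$.
\end{proof}

\section{A local bound on the flag complexity}\label{sec:local}

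\begin{quote}
We construct a polytope close to an arbitrary convex body, and bound the number of
its flags in any prescribed set of directions. It will be used wherever the body
does not resemble a paraboloid.
\end{quote}

The construction is a variant of that of~\cite{AAFM}, which refines the one of
Arya--da~Fonseca--Mount~\cite{ADM}: caps are sorted by volume, and each class is
placed in its own layer. That such constructions bound flags as well as faces was
observed in~\cite{VW}. We give the whole argument because we need a local
conclusion.

We keep the notation of Section~\ref{sec:caps}. For a polytope $P_0$ and a closed
set $E\subset\sph$, let $\chi(E)$ be the number of chains of proper faces of $P_0$
whose largest member has an outer normal in $E$. This bounds both the number of
vertices having a normal in $E$ and the number of maximal flags whose facet has
its normal in $E$.

\begin{lema}\label{lem:background}
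There are constants $c,\Lambda>0$ such that, for $0<\eta<c$, there is a polytope
$P_0$ with $(1-\Lambda\eta)M\subset P_0\subset M$ and the following property.
For a closed set $E\subset\sph$ and an integer $J\ge0$, put
\begin{gather*}
E^\flat:=\bigcup_{u\in E}C(u,\Lambda\eta),\qquad
E^\sharp:=\{u\in\sph:C(u,\Lambda\eta)\text{ meets }E^\flat\},\\
Z_J:=\{u\in\sph:V(u,\eta)\ge c\,2^{-J}\eta^{(d+1)/2}\}.
\end{gather*}
Then,
\begin{equation}\label{eq:local}
\eta^{n/2}\chi(E)\lesssim
 2^{-J}\,\frac{\vol E^\flat}\eta+2^{-J/2}\,|E^\sharp|+4^J\,|E^\sharp\cap Z_J| .
\end{equation}
\end{lema}

\begin{proof}
\textsl{Classes.} For $j\in\Z$, put
\[
w_j:=2^{-|j|/(2d)}\eta\qquad\text{and}\qquad v_j:=2^j\eta^{(d+1)/2}.
\]
By Lemma~\ref{lem:caps}(iii), increasing $j$ by one multiplies $V(u,w_j)/v_j$ by a
factor between $2^{-3/2}$ and $2^{-1/2}$. So, for each $u\in\sph$, there is a
largest $j$ for which this ratio is at least $1$. We call it the \textsl{class} of
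$u$. For this $j$ we have $V(u,w_j)\asymp v_j$.

Among the centroids of the caps $C(u,w_j)$ with $u$ of class $j$, choose a maximal
set $W_j$ for which the regions $M'(x)$ are disjoint. These regions have volume
$\asymp v_j$. By maximality and Lemma~\ref{lem:caps}, we can assign to each $u$ of
class $j$ a point $x_u\in W_j$ such that, for all $\lambda\ge1$,
\begin{equation}\label{eq:witness}
x_u\in C(u,2w_j)\qquad\text{and}\qquad
C(u,\lambda w_j)\subset D_{2(d+1)\lambda}(x_u).
\end{equation}

\textsl{The size of a class.} Let $n_j$ be the number of points of $W_j$ that lie
in $C(u,2w_j)$ for some $u\in E$. We take $\Lambda\ge\max(4,\Lambda_0)$. The regions
$M'(x)$ of these points are then disjoint subsets of $E^\flat$. Hence,
\begin{equation}\label{eq:primal}
n_j\lesssim\frac{\vol E^\flat}{v_j}=2^{-j}\eta^{-n/2}\,\frac{\vol E^\flat}\eta .
\end{equation}
The sets $T_x$ that Lemma~\ref{lem:dual} attaches to these points lie in
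$E^\sharp$, and have measure $\gtrsim w_j^d/v_j$. They have bounded overlap.
Indeed, if $u'\in T_x$, then $M'(x)$ lies in $C(u',2\Lambda_0w_j)$, which has volume
$\lesssim v_j$. Moreover, $V(u',\eta)\ge V(u',w_j)\gtrsim v_j$ for such $u'$. So, if
$c$ is small enough, $T_x\subset Z_J$ whenever $j\ge-J$. We conclude that
\begin{equation}\label{eq:dualcount}
n_j\lesssim2^{j+|j|/2}\,\eta^{-n/2}\,|E^\sharp| ,
\end{equation}
and that $E^\sharp$ may be replaced by $E^\sharp\cap Z_J$ if $j\ge-J$.

Use~\eqref{eq:primal} for $j>J$, use~\eqref{eq:dualcount} for $j<-J$, and use its
refinement for $|j|\le J$. This shows that $\eta^{n/2}\sum_jn_j$ is bounded by a
constant times the right-hand side of~\eqref{eq:local}. Taking $E=\sph$, we also
see that $\bigcup_jW_j$ is finite.

\textsl{The polytope.} Put $\gamma_j:=4\sum_{i\ge j}w_i$, so that
$\gamma_j\lesssim\eta$. Let $P_0$ be the convex hull of the sets
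$(1-\gamma_j)W_j$. If $u$ has class $j$, then~\eqref{eq:witness} gives
\begin{equation}\label{eq:reach}
h_{P_0}(u)\ge(1-\gamma_j-2w_j)\,h_M(u).
\end{equation}
Thus $(1-\Lambda\eta)M\subset P_0\subset M$ if $\Lambda$ is large enough.

Let $(1-\gamma_i)z$, with $z\in W_i$, be a vertex of $P_0$ having $u$ as an outer
normal. By~\eqref{eq:reach}, $\gamma_i\le\gamma_j+2w_j<\gamma_{j-1}$, and so
$i\ge j$. Furthermore, $z\in C(u,t)$ with
\[
t=\frac{\gamma_j-\gamma_i+2w_j}{1-\gamma_i}
 \lesssim\sum_{l=j}^iw_l\lesssim2^{(i-j)/(2d)}w_j .
\]
By~\eqref{eq:witness}, it follows that $M'(z)\subset D_\mu(x_u)$, where $\mu$ is a
fixed constant times $2^{(i-j)/(2d)}$. The volume of this set is
$\lesssim2^{(i-j)/2}v_j$, so it contains $\lesssim2^{-(i-j)/2}$ of the regions
$M'(z)$ with $z\in W_i$.

Summing over $i\ge j$, we find that all vertices with outer normal $u$ belong to a
set of bounded cardinality that depends only on $j$ and $x_u$. Such a set spans a
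bounded number of chains of faces. Therefore $\chi(E)\lesssim\sum_jn_j$.
\end{proof}

\section{Lower bound on the complexity}

\begin{quote}
We cover most of the curved part of the sphere by small cubes on which the support
function is nearly quadratic. On each of them, an admissible polytope gives an
approximation of the paraboloid.
\end{quote}

\subsection{Good tiles}\label{sec:tiles}

From now on, constants may depend on $\Omega$, on $\beta$, and on the bounds for
$\tau_\epsilon$. Any further dependence is shown by a subscript.

In each chart, put $t_\epsilon(x):=|y|\tau_\epsilon(u)$ and $t(x):=|y|\tau(u)$.
A polytope is admissible when
$H_\epsilon-\epsilon t_\epsilon\le h_P\le H_\epsilon$ in every chart.
Let $X$ be the set of interior points of the charts at which~\eqref{eq:tau} holds
and $h$ has a second order expansion with positive definite Hessian $A(x)$.
Let $X_m$ be the subset where the eigenvalues of $A(x)$ lie in $[1/m,m]$.
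By~\eqref{eq:chart},
\[
I=\int_X\omega(x)\,dx,\qquad\text{where }\omega(x):=\sqrt{\det A(x)}\;t(x)^{-n/2}.
\]

Fix $0<\delta<1/10$, an integer $m$, and a large number $L$. For $x\in X_m$, let
$Q$ be the cube of side $L\sqrt\epsilon$ centered at $x$, and let $3Q$ be the
concentric cube three times as large. The \textsl{normal form} at $x$ consists in
using the coordinate
\[
w:=(\epsilon t(x))^{-1/2}A(x)^{1/2}(x'-x)
\]
for a point $x'$, and in replacing each function $F$ of $x'$ by
\[
\frac{F(x')-H_\epsilon(x)-\langle\nabla h(x),x'-x\rangle}{\epsilon\,t(x)} .
\]
In normal form, $Q$ is a parallelepiped of volume $\omega(x)L^n$. For fixed $r$,
the $r$-neighborhood of its boundary has volume $O_{m,r}(L^{n-1})$. We take $L$ so
large, depending on $m$, that the $12$-neighborhood of $Q$ lies in $3Q$.

Call $x$ \textsl{good} if $3Q$ lies in the interior of the chart and, on $3Q$, with
$H_\epsilon$ in normal form,
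\begin{equation}\label{eq:good}
|H_\epsilon-q|\le\delta\qquad\text{and}\qquad|t_\epsilon/t(x)-1|\le\delta .
\end{equation}
Since $H_\epsilon=h+\beta\epsilon|y|$, each $x\in X_m$ is good for all small
$\epsilon$. Given a grid of cubes of side $L\sqrt\epsilon$ in each chart, a
\textsl{good tile} is a cube $Q$ of a grid whose center $x_Q$ is a good point of
$X_m$. The number of good tiles is $O(\epsilon^{-n/2}L^{-n})$.

\begin{lema}\label{lem:tiles}
The grids can be chosen so that, as $\epsilon\to0$, the measure of the part of
$X_m$ not covered by good tiles tends to zero, and
\[
\epsilon^{n/2}\sum_{Q\text{ good}}\omega(x_Q)L^n\longrightarrow\int_{X_m}\omega .
\]
\end{lema}

\begin{proof}
Work in one chart. Let $\omega_m$ and $\omega_{m,\epsilon}$ be the restrictions of
$\omega$ to $X_m$ and to its good points, extended by zero to $\R^n$. By dominated
convergence, $\omega_{m,\epsilon}\to\omega_m$ in $L^1$.

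Translate the grid uniformly at random, and let $\bar x$ be the center of the cube
containing $x$. Then $\bar x-x$ is uniformly distributed in a cube of side
$L\sqrt\epsilon$ about the origin. Since translation is continuous in $L^1$, the
expectation of
\[
\int|\omega_{m,\epsilon}(\bar x)-\omega_m(x)|\,dx
\]
tends to zero. Choose a grid for which this integral is at most its expectation.
Both statements follow, the first because $\omega$ is bounded below on $X_m$ by a
positive constant.
\end{proof}

\subsection{The lower bound}

\begin{lema}\label{lem:lower}
We have
$\liminf_{\epsilon\to0}\epsilon^{n/2}\mathcal N_\phi(\epsilon)\ge\theta_\phi I$.
\end{lema}

\begin{proof}
Let $P$ be admissible and let $Q$ be a good tile. In normal form,
\eqref{eq:good} gives $q-(1+3\delta)\le h_P-\delta\le q$ on $Q$.
By Lemma~\ref{lem:locallower},
\[
\phi(h_P,\operatorname{int}Q)\ge
 (\theta_\phi-\delta)(1+3\delta)^{-n/2}\omega(x_Q)L^n-O_{m,\delta}(L^{n-1}).
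\]
The cells counted here correspond to faces of $P$, and different tiles give
different faces. Summing, and using Lemma~\ref{lem:tiles}, we get
\[
\liminf_{\epsilon\to0}\epsilon^{n/2}\mathcal N_\phi(\epsilon)\ge
 (\theta_\phi-\delta)(1+3\delta)^{-n/2}\int_{X_m}\omega-O_{m,\delta}(1/L).
\]
Let $L\to\infty$, then $m\to\infty$, and then $\delta\to0$.
\end{proof}

\section{Upper bound on the complexity}

\begin{quote}
We start from the polytope of Section~\ref{sec:local}, and splice a nearly optimal
periodic approximant into each good tile. What is left of the original polytope
has negligible complexity.
\end{quote}

In this section, caps are those of the body $M:=\Omega+\beta\epsilon\euc$.

\begin{lema}\label{lem:flat}
Suppose that $h$ has a second order expansion at the interior point $x$ of a
chart, with $\det A(x)=0$, and let $u$ be the corresponding direction. Then
$V(u,\epsilon)=o(\epsilon^{(d+1)/2})$.
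\end{lema}

\begin{proof}
The map $z\mapsto(\ell_z(x),\nabla\ell_z)$ is linear and preserves volume.
If $z\in C(u,\epsilon)$, then $\ell_z\le H_\epsilon$ and
$\ell_z(x)\ge H_\epsilon(x)-O(\epsilon)$. Thus $\ell_z(x)$ is confined to an
interval of length $O(\epsilon)$. Also, for small $\xi$, uniformly in $z$,
\[
\langle\nabla\ell_z-\nabla h(x),\xi\rangle
 \le\tfrac12\langle A(x)\xi,\xi\rangle+o(|\xi|^2)+O(\epsilon).
\]
Taking $|\xi|=\sqrt\epsilon$ shows that
$|\nabla\ell_z-\nabla h(x)|=O_x(\sqrt\epsilon)$. Now let $e$ be a unit vector in the
kernel of $A(x)$, and take $\xi=\pm T\sqrt\epsilon\,e$ with $T$ fixed but
arbitrarily large. This shows that the component of $\nabla\ell_z-\nabla h(x)$
along $e$ is $o(\sqrt\epsilon)$. So the cap has volume $o(\epsilon^{1+n/2})$.
\end{proof}

\begin{lema}\label{lem:upper}
We have
$\limsup_{\epsilon\to0}\epsilon^{n/2}\mathcal N_\phi(\epsilon)\le\theta_\phi I$.
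\end{lema}

\begin{proof}
Fix $\delta$, $m$ and $L$ as in Section~\ref{sec:tiles}, and an integer $J\ge0$.
Use the grids of Lemma~\ref{lem:tiles}. Distances in a good tile are always
measured in its normal form.

\textsl{The construction.} Apply Lemma~\ref{lem:background} to $M$ with
$\eta:=c_1\delta\epsilon$, and let $s$ be the support function of the polytope $P_0$
obtained. We choose the constant $c_1\le1$ so that
\begin{equation}\label{eq:eta}
\Lambda\eta\,H_\epsilon\le\delta\epsilon\,\tau_{\min}
\qquad\text{in every chart,}
\end{equation}
where $\tau_{\min}>0$ is a lower bound for all the functions $\tau_\epsilon$.
Then $P_0$ is admissible, and in the normal form of a good tile we have
$q-2\delta\le s\le q+\delta$.

By Lemma~\ref{lem:periodic} and scaling, there is a periodic polyhedral function
$g$, depending only on $\delta$, with
\[
q-1+2\delta\le g\le q-4\delta,
\]
and with density at most
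$\theta':=(\theta_\phi+\delta)(1-6\delta)^{-n/2}$.
In the normal form of each good tile, apply Lemma~\ref{lem:splice} to $g$ and $s$.
Let $G$ be the positively homogeneous function on $\R^d$ that is given by the
result on each good tile, and by $s$ elsewhere.

Near the boundary of each tile, $G=s$. So $G$ is continuous, piecewise linear, and
locally convex away from the origin. Since $d\ge2$, it is convex, and it is the
support function of a polytope $P$. On a good tile we have $g\le G\le s$, and
so~\eqref{eq:good} shows that $P$ is admissible.

Call $Q^{-6}$ the \textsl{core} of the good tile $Q$. Every cell of $G$ belongs to a
flag, and every flag begins with a $0$-cell, which is the normal of a facet of $P$.
So, the complexity of $P$ is at most $n_1+n_2+n_3$, where
\begin{itemize}
\item $n_1$ counts the relevant cells, or the flags if $\phi=\fl$, having a $0$-cell
in a core;
\item $n_2$ counts the flags whose $0$-cell is interior to a good tile but not in
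its core;
\item $n_3$ counts the flags whose $0$-cell is not interior to any good tile.
\end{itemize}

\textsl{The cores.} On each core, $G=g$. Hence,
\begin{equation}\label{eq:n1}
n_1\le\sum_{Q\text{ good}}\bigl(\theta'\omega(x_Q)L^n+O_{m,\delta}(L^{n-1})\bigr).
\end{equation}

\textsl{Localization of caps.} Let $u$ lie in a good tile $Q$, and let
$z\in C(u,\Lambda\eta)$. The set $U$ of directions $u'$ for which
$z\in C(u',\Lambda\eta)$ is the trace on $\sph$ of a convex cone containing no line,
and so it is connected. In normal form, $\ell_z\le q+1$ on $3Q$, and
by~\eqref{eq:eta} we have $\ell_z\ge q-2$ on $U\cap3Q$.
Lemma~\ref{lem:short} and connectedness now give
\begin{equation}\label{eq:loc}
\text{$U$ lies within distance $5$ of $u$.}
\end{equation}
The same two inequalities show that the gradient of $\ell_z$ differs by at most $4$
from that of $q$ at $u$.

\textsl{The rest of the tiles.} Let $E$ be the intersection of a good tile with a
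closed ball of radius $6$. By~\eqref{eq:loc}, $|E^\sharp|=O_m(\epsilon^{n/2})$.
For $z\in E^\flat$, the function $\ell_z$ differs from the tangent plane of $q$ at
the center of the ball by a bounded amount, both in its value at the center and in
its gradient. In the original coordinates, this says that
$\vol E^\flat=O_m(\epsilon^{1+n/2})$. So~\eqref{eq:local}, with $J=0$, shows that
$O_{m,\delta}(1)$ pieces of $s$ are active on $E$.

Now take a unit ball. By Lemma~\ref{lem:short}, a piece of $s$ that is used in the
splicing, and is active for $G$ at a point of the tile in this ball, is active for
$s$ at a point of the tile in the concentric ball of radius $6$. Also,
$O_\delta(1)$ pieces of $g$ are active on the unit ball. Therefore
$O_{m,\delta}(1)$ flags of $G$ have their $0$-cell in the ball and in the interior
of the tile. Since $Q\setminus Q^{-6}$ is covered by $O_m(L^{n-1})$ unit balls,
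\begin{equation}\label{eq:n2}
n_2=O_{m,\delta}(\epsilon^{-n/2}/L).
\end{equation}

\textsl{Outside the tiles.} Now let $E$ be the set of directions that are not
interior to any good tile. We have $G=s$ on a neighborhood of $E$, and so
$n_3\le\chi(E)$. The set $E^\flat$ lies outside the interior of
$(1-\Lambda\eta)M$, so $\vol E^\flat\lesssim\eta$.

By~\eqref{eq:loc}, $E^\sharp$ is disjoint from all the cores. By
Lemma~\ref{lem:tiles}, the part of $X_m$ outside the cores has measure
$O_m(1/L)+o(1)$. Almost every direction outside $X$ satisfies the hypothesis of
Lemma~\ref{lem:flat}, and so lies outside $Z_J$ for all small $\epsilon$, because
$\eta/\epsilon\le1$ is fixed. By dominated convergence,
\[
\limsup_{\epsilon\to0}|E^\sharp\cap Z_J|\le|X\setminus X_m|+O_m(1/L),
\]
where $X$ and $X_m$ are regarded as subsets of the sphere. From~\eqref{eq:local},
we get
\begin{equation}\label{eq:n3}
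\limsup_{\epsilon\to0}\epsilon^{n/2}n_3
 \le C_\delta\Bigl(2^{-J/2}+4^J\bigl(|X\setminus X_m|+O_m(1/L)\bigr)\Bigr).
\end{equation}

Combining~\eqref{eq:n1}, \eqref{eq:n2} and~\eqref{eq:n3} with
Lemma~\ref{lem:tiles}, and letting $L\to\infty$, we find that
\[
\limsup_{\epsilon\to0}\epsilon^{n/2}\mathcal N_\phi(\epsilon)
 \le\theta'I+C_\delta\bigl(2^{-J/2}+4^J|X\setminus X_m|\bigr).
\]
Let $m\to\infty$, then $J\to\infty$, and finally $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
This follows from Lemmas~\ref{lem:lower} and~\ref{lem:upper}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:flags} and~\ref{thm:faces}, and of
Corollary~\ref{cor:inverse}]
The Hausdorff distance between convex bodies is the uniform distance between their
support functions on $\sph$. Take $\beta=1$ and $\tau_\epsilon=2$ in
Theorem~\ref{thm:general}, and use~\eqref{eq:hug} together with
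Lemmas~\ref{lem:duality} and~\ref{lem:thetaflag}. The corollary follows on
inverting the monotone function $\epsilon\mapsto N_k(\epsilon,\Omega)$.
\end{proof}

\section{Flags and the volume of Hilbert balls}

\begin{quote}
We apply Theorem~\ref{thm:general} to the gap between a large Hilbert ball and the
boundary. We then compute the volume of the ball to leading order, with no
assumption of smoothness.
\end{quote}

We use the normalization of~\cite{VW}, in which the Hilbert distance is half the
logarithm of the cross ratio. Put $\epsilon:=e^{-2R}$. For $x\in\partial\Omega$, the
distance from $o$ to $tx$ is $\frac12\log\frac{a+t}{a(1-t)}$, where $a=a(x)$.
So, the boundary of $B(R)$ consists of the points
\begin{equation}\label{eq:ball}
\bigl(1-\epsilon\,b_\epsilon(x)\bigr)x,\qquad\text{where }
b_\epsilon:=\frac{1+a}{a+\epsilon}\ge1 .
\end{equation}
The functions $b_\epsilon$ are continuous and converge uniformly to
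$b:=(1+a)/a$.

For $p$ interior to $\Omega$, let $\Omega^p$ be the polar of $\Omega-p$. The dual
unit ball of the Hilbert norm at $p$ is $\frac12(\Omega^p-\Omega^p)$. The density
$\sigma(p)$ of the Holmes--Thompson volume is the volume of this set divided by
that of $\euc$. The following estimate replaces the smoothness assumed
in~\cite{BBV}.

\begin{lema}\label{lem:L2}
For $0<s<1$, we have $\int_{(1-s)\Omega}\sigma^2\lesssim s^{-d}$.
\end{lema}

\begin{proof}
Consider the strictly convex function
\[
F(p):=\log\int_{\R^d}e^{\langle p,\xi\rangle-h(\xi)}d\xi=\log(d!\vol\Omega^p).
\]
Its gradient and Hessian at $p$ are the mean and covariance of the probability
density $e^{\langle p,\xi\rangle-h(\xi)-F(p)}$. This density is at most
$e^{-F(p)}$. By Chebyshev's inequality, half of its mass lies in an ellipsoid of
volume $\lesssim(\det\nabla^2F)^{1/2}$. Hence
$\det\nabla^2F\gtrsim e^{2F}\gtrsim\sigma^2$, where the last step uses that the
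difference body of a convex body has comparable volume.

The mean is $d+1$ times the centroid of $\Omega^p$, and so has length
$\lesssim1/s$ if $p\in(1-s)\Omega$. Since $\nabla F$ is injective, the integral of
$\det\nabla^2F$ over $(1-s)\Omega$ is $\lesssim s^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Take $\beta=0$ and $\tau_\epsilon:=(h-h_{B(R)})/\epsilon$. The admissible polytopes
are then those between $B(R)$ and $\Omega$. Given $u'\in\sph$, let
$x_1\in\partial\Omega$ maximize $\langle\cdot,u'\rangle$, and let
$x_2\in\partial\Omega$ correspond under~\eqref{eq:ball} to a maximizer in $B(R)$.
Then
\[
b_\epsilon(x_2)\,h(u')\le\tau_\epsilon(u')\le b_\epsilon(x_1)\,h(u').
\]
So $\tau_\epsilon$ is bounded above and below. If $h$ is differentiable at $u$, then
both $x_1$ and $x_2$ tend to $\nabla h(u)$ as $\epsilon\to0$ and $u'\to u$. Thus
\eqref{eq:tau} holds, with $\tau(u)=b(\nabla h(u))\,h(u)$. By~\eqref{eq:hug},
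$I=2^{-n/2}\mathcal C(\Omega)$. The first limit now follows from
Theorem~\ref{thm:general} and Lemma~\ref{lem:thetaflag}.

For the second, let $x\in\partial\Omega$ and $r\ge1$, and put
\[
\Psi_\epsilon(x,r):=(\epsilon r)^{(d+1)/2}\,\sigma\bigl((1-\epsilon r)x\bigr)
\]
if $\epsilon r\le1/2$, and $\Psi_\epsilon(x,r):=0$ otherwise. In the coordinates
$p=(1-s)x$, we have $dp=(1-s)^n\langle x,\nu\rangle\,ds\,dx$. Therefore,
\[
\epsilon^{n/2}\htvol(B(R))=o(1)+\int_{\partial\Omega}\int_{b_\epsilon(x)}^\infty
 \Psi_\epsilon\,(1-\epsilon r)^n\,\langle x,\nu\rangle\,r^{-n/2}\,\frac{dr}r\,dx .
\]

Suppose that $\partial\Omega$ is twice differentiable at $x$, with second
fundamental form $\mathrm{II}$. Dilate about $x$ by $s^{-1/2}$ along the tangent
hyperplane and by $s^{-1}$ along the line $ox$. As $s\to0$, the image of $\Omega$
converges locally to the set $\{(w,t):t\ge\frac12\mathrm{II}(w)\}$, where $w$ is the
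tangential coordinate and $t$ is the distance from the tangent hyperplane. The
point $(1-s)x$ is sent to $(0,\langle x,\nu\rangle)$, and the Hilbert norms at this
point converge. If $\kappa>0$, the limit is a model of hyperbolic space, whose
volume density at $(0,t)$ is $\sqrt\kappa\,(2t)^{-(d+1)/2}$. If $\kappa=0$, the limit
contains a line and the density tends to zero. In both cases,
\[
\Psi_\epsilon(x,r)\longrightarrow\sqrt\kappa\,\bigl(2\langle x,\nu\rangle\bigr)^{-(d+1)/2}.
\]

By Lemma~\ref{lem:L2}, the functions $\Psi_\epsilon$ are bounded in
$L^2(dx\,dr/r)$ on $\partial\Omega\times[2^j,2^{j+1}]$, uniformly in $\epsilon$ and
$j\ge0$. They are therefore uniformly integrable on each of these sets, and the
factor $r^{-n/2}$ makes the sum over $j$ converge uniformly. So we may pass to the
limit under the integral sign, and we obtain
\[
\lim_{R\to\infty}\frac{\htvol(B(R))}{e^{nR}}
 =\frac2n\int_{\partial\Omega}
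 \frac{\sqrt\kappa\,\langle x,\nu\rangle\,b^{-n/2}}{(2\langle x,\nu\rangle)^{(n+2)/2}}\,dx
 =\frac{\mathcal C(\Omega)}{n\,2^n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
The hypothesis says that $\mathcal C(\Omega)>0$, so the two limits in
Theorem~\ref{thm:hilbert} can be divided.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAFM}
R.~Arya, S.~Arya, G.~D. da~Fonseca, and D.~M. Mount.
Optimal bound on the combinatorial complexity of approximating polytopes.
\emph{ACM Trans. Algorithms} 18, 2022.

\bibitem{ADM}
S.~Arya, G.~D. da~Fonseca, and D.~M. Mount.
On the combinatorial complexity of approximating polytopes.
\emph{Discrete Comput. Geom.} 58, 2017.

\bibitem{BBFK}
G.~Barthel, J.-P. Brasselet, K.-H. Fieseler, and L.~Kaup.
Combinatorial intersection cohomology for fans.
\emph{Tohoku Math. J.} 54, 2002.

\bibitem{BBV}
G.~Berck, A.~Bernig, and C.~Vernicos.
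Volume entropy of Hilbert geometries.
\emph{Pacific J. Math.} 245, 2010.

\bibitem{Bo1}
K.~B\"or\"oczky, Jr.
Approximation of general smooth convex bodies.
\emph{Adv. Math.} 153, 2000.

\bibitem{Bo2}
K.~B\"or\"oczky, Jr.
Polytopal approximation bounding the number of $k$-faces.
\emph{J. Approx. Theory} 102, 2000.

\bibitem{BFV}
K.~J. B\"or\"oczky, F.~Fodor, and V.~V\'igh.
Approximating 3-dimensional convex bodies by polytopes with a restricted number
of edges.
\emph{Beitr\"age Algebra Geom.} 49, 2008.

\bibitem{BL}
P.~Bressler and V.~A. Lunts.
Intersection cohomology on nonrational polytopes.
\emph{Compositio Math.} 135, 2003.

\bibitem{ELR}
G.~Ewald, D.~G. Larman, and C.~A. Rogers.
The directions of the line segments and of the $r$-dimensional balls on the
boundary of a convex body in Euclidean space.
\emph{Mathematika} 17, 1970.

\bibitem{Gr}
P.~M. Gruber.
Asymptotic estimates for best and stepwise approximation of convex bodies~I.
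\emph{Forum Math.} 5, 1993.

\bibitem{Hug}
D.~Hug.
Contributions to affine surface area.
\emph{Manuscripta Math.} 91, 1996.

\bibitem{Ka}
G.~Kalai.
The diameter of graphs of convex polytopes and $f$-vector theory.
In \emph{Applied geometry and discrete mathematics}, Amer. Math. Soc., 1991.

\bibitem{Karu}
K.~Karu.
Hard Lefschetz theorem for nonrational polytopes.
\emph{Invent. Math.} 157, 2004.

\bibitem{MV}
D.~E. McClure and R.~A. Vitale.
Polygonal approximation of plane convex bodies.
\emph{J. Math. Anal. Appl.} 51, 1975.

\bibitem{Ro}
C.~A. Rogers.
The packing of equal spheres.
\emph{Proc. London Math. Soc.} (3) 8, 1958.

\bibitem{Sch}
R.~Schneider.
Zur optimalen Approximation konvexer Hyperfl\"achen durch Polyeder.
\emph{Math. Ann.} 256, 1981.

\bibitem{VW}
C.~Vernicos and C.~Walsh.
Flag-approximability of convex bodies and volume growth of Hilbert geometries.
arXiv:1809.09471, 2018.

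\end{thebibliography}

\end{document}
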